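\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\allowdisplaybreaks

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\bq{\mathbf{q}}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\ud}{\mathrm{\,d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\uln}[1]{{\underline{#1}}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title{Nonexistence of elastic collisions of non-radial bubbles for~the energy-critical wave equation}
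\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing energy-critical wave equation in dimension $N\geq 5$, without any symmetry.
A solution is a pure multi-bubble at an end of its lifespan if it approaches there a sum of decoupled stationary states, with no radiation.
We show that a pure multi-bubble at both ends is stationary if the centres and scales of its bubbles are $O(|t|^{1-\delta})$ for some $\delta>0$ (they are always $o(|t|)$).
For ground states we prove that this bound is automatic if the bubbles have the same sign, or have separated scales, or decouple at an algebraic rate, or if there are at most three of them.
The main tools are the coercivity of the energy near a sum of bubbles and a convexity property of the modulation parameters.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem and the main results}
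Fix $N\geq 5$ and put
$$
D:=\frac{N-2}{2},\qquad p:=\frac{N+2}{N-2},\qquad f(u):=|u|^{p-1}u,\qquad F(u):=\frac{|u|^{p+1}}{p+1}.
$$
This paper concerns real-valued solutions of
\begin{equation}\label{eq:nlw}
\partial_t^2u=\Delta u+f(u),\qquad x\in\bR^N. \tag{NLW}
\end{equation}
Every element of $\cE:=\dot H^1(\bR^N)\times L^2(\bR^N)$ generates a unique maximal solution $(u,\partial_tu)\in C(I;\cE)$, $I=(T_-,T_+)$, with finite Strichartz norms on compact subintervals, see \cite{KM,BCLPZ}. It conserves the energy
$$
E(u,\partial_tu):=\int\frac12(\partial_tu)^2+\frac12|\nabla u|^2-F(u)\ud x.
$$

A \emph{stationary state} is a non-zero solution $Q\in\dot H^1$ of $\Delta Q+f(Q)=0$. If $z=(\lambda,y)\in(0,\infty)\times\bR^N$, then
$$
Q_z(x):=\lambda^{-D}Q\Big(\frac{x-y}{\lambda}\Big)
$$
is again a stationary state, which we call a \emph{bubble} of scale $\lambda$ and centre $y$. The \emph{ground states} are the functions $\pm W_z$, where
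$$
W(x):=(N(N-2))^{D/2}(1+|x|^2)^{-D}.
$$
The decoupling of two bubbles with parameters $z_i=(\lambda_i,y_i)$ and $z_j=(\lambda_j,y_j)$ is measured by
$$
q_{ij}:=\frac{\lambda_i\lambda_j}{\lambda_i^2+\lambda_j^2+|y_i-y_j|^2}.
$$

\begin{definition}\label{def:pure}
A solution $u$ is a \emph{pure multi-bubble at $T_+$} if there are $n\geq1$, stationary states $Q_1,\dots,Q_n$ and continuous functions $z_j(t)=(\lambda_j(t),y_j(t))$, defined for $t$ close to $T_+$, such that
$$
\lim_{t\to T_+}\Big(\Big\|u(t)-\sum_{j=1}^n(Q_j)_{z_j(t)}\Big\|_{\dot H^1}+\|\partial_tu(t)\|_{L^2}+\sum_{i<j}q_{ij}(t)\Big)=0.
$$
Pure multi-bubbles at $T_-$ are defined in the same way.
\end{definition}

Such solutions exist with $n\geq 2$. Jendrej \cite{J19} constructed a radial two-bubble for $N=6$. For $N=5$, Jendrej and Martel \cite{JM} constructed multi-bubbles concentrating at any $n\geq2$ given points, and Jendrej, Zhang and Zhao \cite{JZZ} showed that their rate is the only possible one for ground states of the same sign with comparable scales and distinct limiting centres. On the other hand, radial two-bubbles with opposite signs do not exist \cite{J18}, and Zhang \cite{Zhang} excluded all radial multi-bubbles with $n\geq 2$ in dimensions $4$ and $5$.

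The \emph{collision problem} asks if a non-stationary solution can be a pure multi-bubble at both ends of its lifespan. It would describe an elastic collision: the bubbles interact and then decouple again without emitting any radiation. For radial solutions this is impossible, by the work of Duyckaerts, Kenig and Merle in odd dimensions \cite{DKM13,DKM23}, their work with Martel \cite{DKMM} and Collot \cite{CDKM} in dimensions $4$ and $6$, and that of Jendrej and Lawrie \cite[Proposition 1.7]{JL23} in all dimensions $N\geq4$. Excluding such collisions is the heart of the proofs of radial soliton resolution.

Without symmetry, the results known to us concern either a single bubble \cite{DM,LZ,DKM16}, or solitons travelling at distinct speeds in dimension $5$, for which Martel and Merle proved inelasticity \cite{MM18,MM26}. Here we address the collision problem for any number of bubbles, with no symmetry.

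\begin{mainthm}\label{thm:ground}
Let $N\geq5$ and let $u$ be a pure multi-bubble at $T_-$ and at $T_+$. At each infinite end of the lifespan, suppose that $Q_j=\iota_jW$ with $\iota_j\in\{\pm1\}$, and that at least one of the following conditions holds:
\begin{enumerate}
\item[(a)] $\iota_1=\dots=\iota_n$;
\item[(b)] $\lambda_1(t)\ll\lambda_2(t)\ll\dots\ll\lambda_n(t)$;
\item[(c)] $n\leq3$;
\item[(d)] there is $\delta>0$ such that $q_{ij}(t)\lesssim|t|^{-\delta}$ for all $i<j$.
\end{enumerate}
Then $u$ is stationary.
\end{mainthm}

Nothing is assumed at a finite end. The number of bubbles, their signs and the condition which is used may differ between the two ends. In cases (a), (b) and (c) we assume no rate of convergence and no bound on the parameters. Case (b) contains the radial result for $N\geq5$.

Theorem~\ref{thm:ground} follows at once from the next two statements. The first one holds for arbitrary stationary states, with no non-degeneracy assumption.

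\begin{mainthm}\label{thm:general}
Let $N\geq5$ and let $u$ be a pure multi-bubble at $T_-$ and at $T_+$. Suppose that there is $\delta>0$ such that, at each infinite end of the lifespan,
\begin{equation}\label{eq:growth}
\lambda_j(t)+|y_j(t)|\lesssim|t|^{1-\delta},\qquad j=1,\dots,n.
\end{equation}
Then $u$ is stationary.
\end{mainthm}

The second one involves only one time direction.

\begin{mainthm}\label{thm:rate}
Let $N\geq5$ and let $u$ be a pure multi-bubble at $T_+=+\infty$ with $Q_j=\iota_jW$. If (a), (b) or (c) holds, then for every $\gamma\in(0,1)$, for $t_0$ large and all $T\geq t_0$,
\begin{equation}\label{eq:rate}
\int_{t_0}^T\Big(\|\partial_tu(t)\|_{L^2}^2+\sum_{i<j}q_{ij}(t)^D\Big)\ud t\lesssim T^\gamma,\qquad \lambda_j(T)+|y_j(T)|\lesssim T^{\frac{1+\gamma}{2}}.
\end{equation}
If (d) holds, then \eqref{eq:rate} is true for some $\gamma\in(0,1)$.
\end{mainthm}

\begin{remark}
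We do not know if \eqref{eq:growth} can be dropped in full generality. The bound $\lambda_j+|y_j|=o(|t|)$ always holds, see Lemma~\ref{lem:mod}. What remains open is thus a borderline regime in which the parameters are $o(|t|)$ but not $O(|t|^{1-\delta})$ for any $\delta>0$. For ground states it requires at least four bubbles, of both signs, and a decoupling slower than any power of $|t|$. In the constructions quoted above all the parameters are bounded.
\end{remark}

\begin{remark}
Conditions (a), (b) and (c) are used only in Lemma~\ref{lem:field}, which says that the forces between the bubbles do not cancel. Cancellations can occur in general. Their role for the critical heat equation is studied by Kim and Merle \cite{KimMerle}.
\end{remark}

\subsection{Outline of the proof}\leavevmode

\step{Step 1.} The radial arguments rely on the ordering of the scales or on radial channel of energy estimates, and neither is available here. We use instead a Morawetz multiplier \cite{Mor} whose radius grows linearly in $|t|$. Integrated over the whole lifespan, it bounds the local kinetic energy in terms of the size of $z=(z_1,\dots,z_n)$. If $z$ is bounded, this already shows that $u$ is stationary.

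\step{Step 2.} If $z$ is unbounded, we rescale the curve $t\mapsto z(t)$ and show that any limit $\zeta$ satisfies $\frac12(|\zeta|_*^2)''\geq|\zeta'|_*^2$ for a suitable Euclidean norm. This is a version of the Lagrange--Jacobi identity of celestial mechanics. It comes from the virial identity, whose use in the collision problem goes back to \cite{DM,JL18}, and needs no knowledge of the interactions. It follows that $|\zeta|_*$ is convex, so it cannot grow sublinearly. This gives Theorem~\ref{thm:general}.

\step{Step 3.} Theorem~\ref{thm:rate} rests on the idea by which Jendrej \cite{J18} excluded two-bubbles with opposite signs. The energy of a pure multi-bubble is exactly $nE(W,0)$, and the energy is coercive up to hyperbolic modes, which are controlled because the solution stays close to the bubbles. Hence the whole remainder, kinetic energy included, must be paid for by a net attraction between the bubbles. If \eqref{eq:rate} fails, the convexity from Step~2 produces long time intervals on which the bubbles move almost uniformly. There the forces, and with them the attraction, are negligible on average, and this contradicts the coercivity.

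\subsection{Notation}
We write $\la\cdot,\cdot\ra$ for the $L^2$ pairing, $u_t:=\partial_tu$, $\Lambda:=D+x\cdot\nabla$, and $\nabla_{\!\top}$ for the part of the gradient orthogonal to $x$. The $L^2$-critical rescaling is $\Psi_{\uln z}:=\lambda^{-1}\Psi_z$. Coordinates of $z_j$ are denoted $z_{j,a}$, $0\leq a\leq N$, with $z_{j,0}=\lambda_j$. We set
$$
e(u):=|\nabla u|^2+|x|^{-2}u^2+|u|^{p+1}.
$$
Constants may depend on the solution. Unless stated otherwise, $o(1)$ refers to $t\to T_+$.

\section{Convexity properties of the modulation parameters}

\subsection{Modulation near a sum of bubbles}
Let $u$ be a pure multi-bubble at $T_+$. Elliptic regularity, applied to $Q_j$ and to its Kelvin transform, gives $|\nabla^kQ_j|\lesssim(1+|x|)^{2-N-k}$ for $k\leq2$. Since $N\geq5$, the functions
$$
\Phi_{j,0}:=-\Lambda Q_j,\qquad \Phi_{j,a}:=-\partial_{x_a}Q_j\quad(1\leq a\leq N)
$$
belong to $H^1$. For fixed $j$ they are linearly independent, since otherwise $Q_j$ would be invariant under a one-parameter group of translations or dilations. Choose $\cZ_{j,a}\in C_c^\infty$ such that $\la\cZ_{j,a},\Phi_{j,b}\ra=\delta_{ab}$, and equip $\bR^{n(N+1)}$ with the scalar product
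$$
(\xi,\wt\xi)_*:=\sum_{j,a,b}\xi_{j,a}\wt\xi_{j,b}\la\Phi_{j,a},\Phi_{j,b}\ra,\qquad|\xi|_*^2:=(\xi,\xi)_*.
$$
Given parameters $z(t)$, we write
$$
U(t):=\sum_j(Q_j)_{z_j(t)},\qquad g(t):=u(t)-U(t),\qquad\Phi(t)\xi:=\sum_{j,a}\xi_{j,a}(\Phi_{j,a})_{\uln{z_j(t)}}.
$$
The pairing of two fixed profiles rescaled by $z_i$ and $z_j$ tends to zero with $q_{ij}$, both in $L^2\times L^2$ and in $\dot H^{-1}\times\dot H^1$. Together with a direct computation, this gives
\begin{equation}\label{eq:Phi}
\la\Phi\xi,\Phi\wt\xi\ra=(\xi,\wt\xi)_*+o(1)|\xi||\wt\xi|,\qquad\partial_tU=\Phi z',\qquad\Lambda U=-\Phi z.
\end{equation}

\begin{lemma}\label{lem:mod}
After changing each $z_j$ by $o(\lambda_j)$, we can assume that $z$ is of class $C^1$ on some interval $[t_0,T_+)$, that $\|g\|_{\dot H^1}\to0$, and that
\begin{equation}\label{eq:orth}
\la(\cZ_{j,a})_{\uln{z_j}},g\ra=0\qquad\text{for all }j,a.
\end{equation}
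For every Schwartz function $\Psi$ we then have
\begin{equation}\label{eq:test}
\ddt\la\Psi_{\uln{z_j}},g\ra=\la\Psi_{\uln{z_j}},u_t\ra-\sum_az_{j,a}'\la\Psi,\Phi_{j,a}\ra+o(1)|z'|.
\end{equation}
In particular,
\begin{equation}\label{eq:mod}
z_{j,a}'=\la(\cZ_{j,a})_{\uln{z_j}},u_t\ra+o(1)|z'|,\qquad|z'|\lesssim\|u_t\|_{L^2(|x|\leq C|z|)}.
\end{equation}
Hence $z$ is bounded if $T_+<\infty$, and $|z(t)|=o(t)$ if $T_+=\infty$.
\end{lemma}
\begin{proof}
Let $\wt z$ be the parameters of Definition~\ref{def:pure}. For fixed $t$, put $z_j=\wt z_j+\wt\lambda_j\xi_j$ and consider the map
$$
\xi\mapsto\big(\lambda_j^{-1}\la(\cZ_{j,a})_{\uln{z_j}},u-U\ra\big)_{j,a}.
$$
Its value at $0$ is $o(1)$ and, by decoupling, its differential is $-\mathrm{Id}+O(|\xi|)+o(1)$. For $t$ close to $T_+$ it therefore has a unique zero in a fixed small ball, and this zero is $o(1)$. The equations \eqref{eq:orth} are $C^1$ in $(t,z)$, so $z$ is $C^1$ by uniqueness and the Implicit Function Theorem.

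To get \eqref{eq:test}, we use $g_t=u_t-\Phi z'$, decoupling, and the bound $|\la\partial_t\Psi_{\uln{z_j}},g\ra|\lesssim|z_j'|\|g\|_{\dot H^1}$. Taking $\Psi=\cZ_{j,a}$, which has compact support, gives \eqref{eq:mod}. The last claim follows since $\|u_t\|_{L^2}\to0$.
\end{proof}

From now on $z$ denotes these parameters. If $T_+=\infty$, we take $t_0\geq1$.

\subsection{Space-time estimates}
In this subsection $u$ is a pure multi-bubble at both ends. In particular it is bounded in $\cE$, and $z(t)$ is defined near both ends of $I$. Set
$$
L(T):=1+\sup_{|t|\leq T}|z(t)|_*,\qquad K(T):=\int_{I\cap[-T,T]}\int_{|x|\leq T}u_t^2\ud x\ud t,
$$
where the supremum is over the times at which $z$ is defined (and is $0$ if there are none). For every $\eta_0>0$ there is $C_0$ such that
\begin{equation}\label{eq:ext}
\int_{|x|\geq C_0L(|t|)}e(u(t))\ud x\leq\eta_0\qquad\text{for all }t\in I.
\end{equation}
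Close to the ends this follows from $g\to0$ and the decay of the $Q_j$. On the remaining compact interval it follows from the continuity of $u$.

\begin{lemma}\label{lem:morawetz}
For all $T\geq1$ there holds
$$
K(T)\lesssim T\int_T^\infty\frac{L(\tau)^2}{\tau^3}\ud\tau.
$$
\end{lemma}
\begin{proof}\leavevmode

\step{Step 1 -- The multiplier.}
Define $\beta$ and $h$ on $[0,\infty)$ by
$$
\beta(0)=0,\qquad\beta'(\rho)=(1-\rho^2)_+^2,\qquad h(\rho):=\frac{\beta-\rho\beta'}{\rho^3}.
$$
For $\rho\leq1$ we have $h=\frac43-\frac45\rho^2\geq\frac8{15}$ and $\beta'''\geq-4$. For $\rho\geq1$ we have $h=\frac8{15}\rho^{-3}$ and $\beta'''=0$. Thus
\begin{equation}\label{eq:h}
0<h\leq\tfrac43,\qquad\beta'\leq2h,\qquad\tfrac14\beta'''+2h\geq\tfrac18h.
\end{equation}
Let $0<\sigma\ll\eta\ll1$ be constants depending only on $N$. Put $R(t):=\max(2T,\sigma|t|)$, $\rho:=|x|/R(t)$ and
$$
X:=\beta(\rho)\frac{x}{|x|},\qquad\psi:=\frac{(1-\eta\rho^2)\beta'}{R},\qquad
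\phi:=\frac12\dv X-\psi=\frac1R\Big(\frac{N-1}{2}\frac\beta\rho-\frac12\beta'+\eta\rho^2\beta'\Big).
$$
Note that $\phi$ is $C^{1,1}$ in $x$. Let $P(t):=-\int u_t(X\cdot\nabla u+\phi u)\ud x$. Since $|X|\leq1$ and $|\phi|\lesssim|x|^{-1}$, Hardy's inequality gives $|P|\lesssim\|u_t\|_{L^2}$, so $P\to0$ at both ends of $I$. By Lemma~\ref{lem:identities},
\begin{multline}\label{eq:dP}
P'=\int\psi\,(u_t^2-|\nabla u|^2)+\nabla X(\nabla u,\nabla u)-\frac12(\Delta\phi)u^2\\
+\Big(\psi-\frac{\dv X}{N}\Big)|u|^{p+1}-u_t(X_t\cdot\nabla u+\phi_tu)\ud x.
\end{multline}

\step{Step 2 -- Positivity.}
A computation gives
\begin{gather*}
\nabla X(\nabla u,\nabla u)-\psi|\nabla u|^2=R^{-1}\big(\eta\rho^2\beta'|\nabla u|^2+\rho^2h|\nabla_{\!\top}u|^2\big),\\
\psi-\frac{\dv X}{N}=-R^{-1}\Big(\eta\rho^2\beta'+\frac{N-1}{N}\rho^2h\Big)\geq-2R^{-1}\rho^2h,\\
-\frac12\Delta\phi=R^{-3}\Big(\frac14\beta'''+\frac{(N-1)(N-3)}{4}h+O(\eta)\mathbf 1_{\rho\leq1}\Big)\geq\frac{h}{10R^3}.
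\end{gather*}
In the last line we used \eqref{eq:h} and $N\geq5$, and we fixed $\eta$ small enough. Next, $|X_t|\leq\sigma R^{-1}\rho\beta'$. Writing $\phi=R^{-1}\phi_1(\rho)$, we have $\phi_t=-R'R^{-2}(\rho\phi_1)'$. The function $(\rho\phi_1)'$ is Lipschitz and vanishes for $\rho\geq1$, so $|\phi_t|\lesssim\sigma R^{-2}\sqrt{\beta'}$. Therefore
$$
|u_t(X_t\cdot\nabla u+\phi_tu)|\lesssim\sigma R^{-1}\big(\beta'u_t^2+\rho^2\beta'|\nabla u|^2+R^{-2}hu^2\big).
$$
For $\sigma$ small enough, \eqref{eq:dP} yields
$$
RP'\geq\int\frac14\beta'u_t^2+\rho^2h\Big(|\nabla_{\!\top}u|^2+\frac{u^2}{20|x|^2}-2|u|^{p+1}\Big)\ud x.
$$
Take $\eta_0$ small in \eqref{eq:ext}. By Lemma~\ref{lem:sphere}, the last bracket has a non-negative integral over almost every sphere $|x|=r\geq C_0L(|t|)$. In the region $|x|\leq C_0L(|t|)$ we have $\rho^2h\lesssim L(|t|)^2R^{-2}$. Hence
$$
P'(t)\geq\frac1{4R(t)}\int\beta'(\rho)u_t^2\ud x-C\frac{L(|t|)^2}{R(t)^3}.
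$$
We integrate over $I$. For $|t|\leq T$ and $|x|\leq T$ we have $R=2T$ and $\beta'\geq\frac12$. Since $L$ is non-decreasing, the conclusion follows.
\end{proof}

Away from the bubbles, the kinetic energy controls the rest of the energy.

\begin{lemma}\label{lem:hardy}
Let $T\geq1$ and $v>0$ be such that $L(\tau)\leq v\tau$ and $K(\tau)\leq v^2\tau$ for all $\tau\geq T$. Then for $0<r\leq T$,
$$
\int_{I\cap[-T,T]}\int_{r\leq|x|\leq T}e(u)\ud x\ud t\lesssim T\Big(v^2+\Big(\frac{Tv}{r}\Big)^{5/2}\Big).
$$
\end{lemma}
\begin{proof}
Put $\tau:=\max(T,|t|)$ and
$$
\varphi(t,x):=\min\Big(\frac{T^2|x|}{r\tau^2},\ \frac T\tau,\ \frac T{|x|}\Big)^{5/4}.
$$
This function does not depend on $t$ in the region $|x|\geq\tau$. Thus $|\nabla\varphi|\leq\frac54\varphi/|x|$ and $|\varphi_t|\leq\frac52\varphi/|x|$. By Lemma~\ref{lem:identities},
$$
\ddt\int\varphi^2uu_t\ud x=\int\varphi^2u_t^2+2\varphi\varphi_tuu_t-|\nabla(\varphi u)|^2+|\nabla\varphi|^2u^2+\varphi^2|u|^{p+1}\ud x.
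$$
Since $D\geq\frac32$, Hardy's inequality gives
$$
\int|\nabla\varphi|^2u^2\leq\frac{25}{36}\|\varphi u\|_{\dot H^1}^2,\qquad\int|2\varphi\varphi_tuu_t|\leq\frac1{10}\|\varphi u\|_{\dot H^1}^2+C\int\varphi^2u_t^2.
$$
We split the nonlinear term at $|x|=C_0L(|t|)\leq C_0v\tau$. If $\eta_0$ is small, then \eqref{eq:ext} and the H\"older and Sobolev inequalities give
$$
\int\varphi^2|u|^{p+1}\leq\frac1{10}\|\varphi u\|_{\dot H^1}^2+C\Big(\frac{Tv}{r}\Big)^{5/2}\Big(\frac T\tau\Big)^{5/2}.
$$
As $|x|\varphi^2\leq T$, the integral $\int\varphi^2uu_t$ tends to $0$ at both ends of $I$. Moreover,
$$
\int_I\int\varphi^2u_t^2\lesssim\sum_{k\geq0}2^{-5k/2}K(2^kT)\lesssim Tv^2.
$$
It follows that $\int_I\|\varphi u\|_{\dot H^1}^2\ud t\lesssim T(v^2+(Tv/r)^{5/2})$. Finally, $\int e(\varphi u)\ud x\lesssim\|\varphi u\|_{\dot H^1}^2$ because $u$ is bounded in $L^{p+1}$, and $\varphi=1$ for $|t|\leq T$ and $r\leq|x|\leq T$.
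\end{proof}

\subsection{Rescaled trajectories}\label{ssec:rescaled}
In this subsection we only assume that $u$ is a pure multi-bubble at $T_+=\infty$. Let $T_m\to\infty$ and $v_m\to0$ be positive sequences such that $T_mv_m\to\infty$. Suppose that for every $S\geq1$, all $m$ and all $0<r\leq T_m$,
\begin{equation}\label{eq:H}
\begin{aligned}
\int_{t_0}^{ST_m}\int_{|x|\leq T_m}u_t^2\ud x\ud t&\leq C_ST_mv_m^2,\\
\int_{t_0}^{ST_m}\int_{r\leq|x|\leq T_m}e(u)\ud x\ud t&\leq C_ST_m\Big(v_m^2+\Big(\frac{T_mv_m}{r}\Big)^{5/2}\Big).
\end{aligned}
\end{equation}
Choose smooth logarithmic cut-offs $0\leq\chi_m\leq1$ such that
$$
\chi_m(x)=1\ \text{ for }|x|\leq v_m^{1/5}T_m,\qquad\chi_m(x)=0\ \text{ for }|x|\geq v_m^{1/10}T_m,\qquad\sup_x|x||\nabla\chi_m|\to0,
$$
and set
$$
\zeta_m(s):=\frac{z(\max(sT_m,t_0))}{T_mv_m},\qquad w_m(s):=\frac{\chi_mu_t(sT_m)}{v_m}.
$$
Convergence of measures on $(0,\infty)$ is understood against compactly supported continuous functions.

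\begin{proposition}\label{prop:convex}
Along a subsequence, $\zeta_m$ converges locally uniformly on $[0,\infty)$ to some $\zeta\in H^1_{\mathrm{loc}}([0,\infty))$, and $\|w_m(s)\|_{L^2}^2\ud s$ converges to a measure $\mu$ on $(0,\infty)$. For every $\xi\in\bR^{n(N+1)}$,
\begin{equation}\label{eq:defect}
\|w_m(s)-\Phi(sT_m)\xi\|_{L^2}^2\ud s\rightharpoonup\mu+\big(|\xi|_*^2-2(\zeta',\xi)_*\big)\ud s.
\end{equation}
The function $\ell:=|\zeta|_*$ is convex, $\ell(0)=0$, and, $\ell'$ being the left derivative,
\begin{equation}\label{eq:mu}
\mu((0,s))=\ell(s)\ell'(s)\qquad\text{for all }s>0.
\end{equation}
\end{proposition}
\begin{proof}
Throughout the proof $t=sT_m$, and $o(1)$ refers to $m\to\infty$.

\step{Step 1 -- Compactness.}
Since $|z(t)|=o(t)$, estimates \eqref{eq:mod} and \eqref{eq:H} show that $\zeta_m'$ is bounded in $L^2(0,S)$ for every $S$. Also $\zeta_m(0)\to0$. This gives $\zeta$ and $\mu$, with $\zeta(0)=0$ and $\zeta_m'\rightharpoonup\zeta'$. It also gives
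\begin{equation}\label{eq:size}
|z(t)|\leq C_ST_mv_m\ll v_m^{1/5}T_m\qquad\text{for }t_0\leq t\leq ST_m.
\end{equation}

Let $\Psi\in C_c^\infty$. Locally uniformly in $s>0$ we have $|\la\Psi_{\uln{z_j}},g\ra|\lesssim\lambda_j\|g\|_{\dot H^1}=o(T_mv_m)$, and $\chi_m=1$ on the support of $\Psi_{\uln{z_j}}$ for large $m$. Dividing \eqref{eq:test} by $v_m$, we find
$$
\la w_m,\Psi_{\uln{z_j}}\ra\rightharpoonup\sum_a\zeta_{j,a}'\la\Psi,\Phi_{j,a}\ra\qquad\text{weakly in }L^2_{\mathrm{loc}}(0,\infty).
$$
By density this holds for all $\Psi\in L^2$. Hence, for every $\xi$,
\begin{equation}\label{eq:weak}
\la w_m,\Phi\xi\ra\rightharpoonup(\zeta',\xi)_*.
\end{equation}
Together with \eqref{eq:Phi}, this proves \eqref{eq:defect}. The limit in \eqref{eq:defect} is a non-negative measure. Letting $\xi$ run over a countable dense set, we deduce that
\begin{equation}\label{eq:lower}
\mu\geq|\zeta'|_*^2\ud s.
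\end{equation}

\step{Step 2 -- The virial functional.}
Let $J\subset(0,\infty)$ be compact. We claim that
\begin{equation}\label{eq:Lambda}
\int_J\|\chi_m\Lambda u+\Phi z\|_{L^2}^2\ud s=o(T_m^2v_m^2).
\end{equation}
Fix $A$ large. For $|x|\leq AT_mv_m$ the function under the norm equals $\Lambda g$, by \eqref{eq:Phi}. Its $L^2$ norm on this ball is $\lesssim AT_mv_m\|g\|_{\dot H^1}=o(T_mv_m)$. In the region $|x|\geq AT_mv_m$, by \eqref{eq:size} the norm of $\Phi z$ is at most $\epsilon(A)T_mv_m$, where $\epsilon(A)\to0$ as $A\to\infty$. For the remaining term we use $|\Lambda u|^2\lesssim|x|^2e(u)$ and sum \eqref{eq:H} over the radii $r=2^kAT_mv_m\leq v_m^{1/10}T_m$, $k\geq 0$:
$$
\int_J\|\chi_m\Lambda u\|_{L^2(|x|\geq AT_mv_m)}^2\ud s\lesssim\sum_rr^2\Big(v_m^2+\Big(\frac{T_mv_m}{r}\Big)^{5/2}\Big)\lesssim\big(v_m^{1/5}+A^{-1/2}\big)T_m^2v_m^2.
$$
Letting $m\to\infty$ and then $A\to\infty$ proves \eqref{eq:Lambda}. Now set
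$$
P_m(s):=-\frac1{T_mv_m^2}\int\chi_m^2u_t\,\Lambda u\ud x.
$$
By \eqref{eq:Lambda}, $P_m-\la w_m,\Phi\zeta_m\ra\to0$ in $L^1(J)$. By \eqref{eq:weak} and the uniform convergence of $\zeta_m$, we get $P_m\to(\zeta,\zeta')_*$ in the sense of distributions on $(0,\infty)$.

\step{Step 3 -- Convexity.}
Lemma~\ref{lem:identities} with $X=\chi_m^2x$ and $\phi=D\chi_m^2$ gives
$$
\big|P_m'(s)-\|w_m(s)\|_{L^2}^2\big|\lesssim v_m^{-2}\int|x||\nabla\chi_m|\,\big(u_t^2+e(u)\big)\ud x.
$$
By \eqref{eq:H} with $r=v_m^{1/5}T_m$, the right hand side tends to $0$ in $L^1(J)$. Thus $H:=\frac12|\zeta|_*^2$ satisfies $H''=\mu$ on $(0,\infty)$. Since $(H')^2\leq2H|\zeta'|_*^2$, it follows from \eqref{eq:lower} that for every $\epsilon>0$,
$$
\big(\sqrt{2H+\epsilon}\big)''=\frac{(2H+\epsilon)H''-(H')^2}{(2H+\epsilon)^{3/2}}\geq0
$$
as a measure. Letting $\epsilon\to0$, we see that $\ell$ is convex. Finally, $H'=\ell\ell'$ tends to $0$ as $s\to0$, which gives \eqref{eq:mu}.
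\end{proof}

\subsection{Multi-bubbles with slowly growing parameters}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
If $L$ is bounded, then Lemma~\ref{lem:morawetz} gives $K(T)\lesssim1/T$. Since $K$ is non-decreasing, $K\equiv0$ and $u$ is stationary.

Suppose that $L$ is unbounded. Decreasing $\delta$, we can assume that $\delta<1$ and $L(T)=o(T^{1-\delta})$. For $m$ large, let $T_m$ be a maximum point of $L(T)/T^{1-\delta}$ on $[m,\infty)$ (a P\'olya peak), and let $v_m:=L(T_m)/T_m$. Then $v_m\to0$, $T_mv_m\to\infty$ and
\begin{equation}\label{eq:peak}
L(sT_m)\leq s^{1-\delta}T_mv_m\qquad\text{for }s\geq1.
\end{equation}
By Lemma~\ref{lem:morawetz}, $K(\tau)\lesssim v_m^2\tau$ for $\tau\geq T_m$. We can therefore apply Lemma~\ref{lem:hardy} with $T=ST_m$ and $v=Cv_m$, and \eqref{eq:H} holds at each infinite end.

The parameters are bounded near a finite end. Passing to a subsequence and reversing time if necessary, we can thus assume that $T_+=\infty$ and that the supremum defining $L(T_m)$ is attained in $[t_0,T_m]$. The function $\ell$ given by Proposition~\ref{prop:convex} then satisfies $\max_{[0,1]}\ell=1$. It is convex and vanishes at $0$, so $\ell(s)\geq s$ for $s\geq1$. But \eqref{eq:peak} gives $\ell(s)\leq s^{1-\delta}$, a contradiction.
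\end{proof}

\section{Nonexistence of elastic collisions of ground states}

In this section $u$ is a pure multi-bubble at $T_+=\infty$ with $Q_j=\iota_jW$. We write $W_j:=W_{z_j}$ and
$$
\bq:=\sum_{i<j}q_{ij}^D,\qquad\cI:=\sum_{i<j}\iota_i\iota_jq_{ij}^D,\qquad\cN^2:=\|g\|_{\dot H^1}^2+\|u_t\|_{L^2}^2+\bq.
$$
Thus $\cN\to0$ and $|z'|\lesssim\cN$. We increase $t_0$ when necessary.

\subsection{Coercivity near a sum of ground states}
We recall the spectral properties of $-\Delta-f'(W)$, see \cite{Rey,DM,LZ}. Its kernel in $\dot H^1$ is spanned by $\Lambda W$ and the $\partial_{x_a}W$. It has exactly one negative eigenvalue $-\nu^2$, which is simple, with a Schwartz eigenfunction $\cY$ orthogonal to the kernel. Consequently, there is $c_0>0$ such that for each $j$ and all $h\in\dot H^1$,
\begin{equation}\label{eq:coer-one}
\la\cY,h\ra=\la\cZ_{j,0},h\ra=\dots=\la\cZ_{j,N},h\ra=0\quad\Rightarrow\quad\int f'(W)h^2\leq(1-c_0)\|h\|_{\dot H^1}^2.
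\end{equation}

Let $M_1(x)$ and $M_2(x)$ be the largest and the second largest of the numbers $W_1(x),\dots,W_n(x)$, with $M_2=0$ if $n=1$. The function $\cR:=f(U)-\sum_jf(\iota_jW_j)$ satisfies $|\cR|\lesssim M_1^{p-1}M_2$. Since $\frac p{p+1}>\frac12$, Lemma~\ref{lem:inter} gives
\begin{equation}\label{eq:R}
\|\cR\|_{L^{(p+1)/p}}\lesssim\|M_1^{p-1}M_2\|_{L^{(p+1)/p}}=o(\sqrt\bq).
\end{equation}

\begin{lemma}\label{lem:coer}
There are $c,C>0$ such that for $t$ large and all $h\in\dot H^1$ which satisfy \eqref{eq:orth} in place of $g$,
$$
\int|\nabla h|^2-f'(U)h^2\ud x\geq c\|h\|_{\dot H^1}^2-C\sum_j\lambda_j^{-2}\la\cY_{\uln{z_j}},h\ra^2.
$$
\end{lemma}
\begin{proof}
Otherwise there are times $t_k\to\infty$ and admissible functions $h_k$ such that $\|h_k\|_{\dot H^1}=1$, $\lambda_j^{-1}\la\cY_{\uln{z_j}},h_k\ra\to0$ and $\liminf\int f'(U)h_k^2\geq1$. Along a subsequence, $\lambda_j^Dh_k(y_j+\lambda_j\,\cdot)$ converges weakly in $\dot H^1$ to some $h^j$, which satisfies the conditions in \eqref{eq:coer-one}. By decoupling, $\sum_j\|h^j\|_{\dot H^1}^2\leq1$ and $\|f'(U)-\sum_jf'(W_j)\|_{L^{N/2}}\to0$. Since $h\mapsto\int f'(W)h^2$ is weakly continuous,
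$$
\lim_{k\to\infty}\int f'(U)h_k^2=\sum_j\int f'(W)(h^j)^2\leq1-c_0,
$$
a contradiction.
\end{proof}

The hyperbolic modes are measured by
$$
a_j:=\lambda_j^{-1}\la\cY_{\uln{z_j}},g\ra,\qquad b_j:=\la\cY_{\uln{z_j}},u_t\ra.
$$
The next lemma is the energy argument of \cite{J18}, for $n$ bubbles and without symmetry.

\begin{lemma}\label{lem:energy}
For $t$ large there holds
\begin{equation}\label{eq:energy}
\cN^2\lesssim\bq+\sum_ja_j^2,\qquad-\cI\leq C\sum_ja_j^2+o(\bq).
\end{equation}
\end{lemma}
\begin{proof}
Let $\omega_{ij}:=\int W_i^pW_j=\int\nabla W_i\cdot\nabla W_j$. Expanding $F$ at each point around the largest bubble, we get
$$
\Big|F(U)-\sum_jF(W_j)-\sum_{i\neq j}\iota_i\iota_jW_i^pW_j\Big|\lesssim M_1^{p-1}M_2^2+M_1M_2^p.
$$
Hence, with the constant $\kappa>0$ of Lemma~\ref{lem:inter},
$$
E(U,0)=nE(W,0)-\sum_{i<j}\iota_i\iota_j\omega_{ij}+o(\bq)=nE(W,0)-\kappa\cI+o(\bq).
$$
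By conservation of energy, it follows that $E(u,u_t)=nE(W,0)$. Taylor's formula now gives
$$
0=-\kappa\cI+\frac12\|u_t\|_{L^2}^2-\la\cR,g\ra+\frac12\int|\nabla g|^2-f'(U)g^2\ud x+o(\cN^2).
$$
Using \eqref{eq:R} and Lemma~\ref{lem:coer}, we obtain
$$
c\big(\|g\|_{\dot H^1}^2+\|u_t\|_{L^2}^2\big)\leq\kappa\cI+C\sum_ja_j^2+o(\bq),
$$
which implies both estimates.
\end{proof}

\subsection{Forces between the bubbles}

\begin{lemma}\label{lem:force}
Let $\Psi\in\dot H^1$ satisfy $|\Psi|\lesssim W$. Then
\begin{equation}\label{eq:force}
\la\partial_t^2u,\Psi_{z_j}\ra=\la g,(\Delta+f'(W_j))\Psi_{z_j}\ra+\sum_{i\neq j}\iota_i\la f'(W_j)W_i,\Psi_{z_j}\ra+O\Big(\int W_j^{p-1}g^2\Big)+o(\cN^2).
\end{equation}
Moreover,
\begin{equation}\label{eq:modes}
\ddt(\lambda_ja_jb_j)=\nu^2a_j^2+b_j^2+o(\cN^2).
\end{equation}
\end{lemma}
\begin{proof}
Put $h:=u-\iota_jW_j$. Then $\partial_t^2u=\Delta g+f'(W_j)h+\cR_j$, where
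$$
\cR_j:=f(u)-\sum_if(\iota_iW_i)-f'(W_j)h.
$$
We claim that
\begin{equation}\label{eq:pointwise}
W_j|\cR_j|\lesssim W_j^{p-1}g^2+|g|^{p+1}+M_1^{p-1}M_2|g|+M_1^{p-1}M_2^2+M_1M_2^p.
\end{equation}
Where $W_j=M_1$, this follows from $|h|\lesssim M_2+|g|$ and from the inequality
$$
|w|\,|f(w+h)-f(w)-f'(w)h|\lesssim|w|^{p-1}h^2+|h|^{p+1},
$$
which is checked separately for $|h|\leq\frac12|w|$ and $|h|\geq\frac12|w|$. Elsewhere $W_j\leq M_2$, and we write $\cR_j=f(U+g)-f(U)+\cR-f'(W_j)h$. This gives
$$
W_j|\cR_j|\lesssim M_2\big(M_1^{p-1}|g|+|g|^p+M_1^{p-1}M_2+M_2^{p-1}(M_1+|g|)\big),
$$
and \eqref{eq:pointwise} follows since $M_2|g|^p\leq M_2^{p+1}+|g|^{p+1}$. By \eqref{eq:R} and Lemma~\ref{lem:inter}, the last four terms of \eqref{eq:pointwise} have integrals $o(\cN^2)$. This proves \eqref{eq:force}.

For $\Psi=\cY$, \eqref{eq:force} gives $\lambda_jb_j'=\nu^2a_j+O(\cN^2)$, and \eqref{eq:test} gives $(\lambda_ja_j)'=b_j+o(\cN)$. These imply \eqref{eq:modes}.
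\end{proof}

A functional equivalent to $\lambda_ja_jb_j$ is used in \cite{JL23}. As we only need time averages, it replaces the refined unstable mode of \cite{J18}. The next lemma is a non-radial counterpart of the weighted sums of \cite{DKM23,JL23}.

\begin{lemma}\label{lem:field}
Suppose that (a), (b) or (c) holds. There are constants $A\geq0$, $c>0$ and locally Lipschitz functions $Z_j(t)\in\bR^{N+1}$ such that, for $t$ large,
\begin{equation}\label{eq:field}
|Z_j|\lesssim\lambda_j,\qquad|Z_j'|\lesssim|z'|,\qquad Z\cI:=\sum_jZ_j\cdot\nabla_{z_j}\cI\geq A\cI+c\,\bq.
\end{equation}
\end{lemma}
\begin{proof}
For $n=1$ take $Z=0$. For $n\geq2$ we use the identities
\begin{equation}\label{eq:logq}
\lambda_i\partial_{\lambda_i}\log q_{ij}=1-2q_{ij}\frac{\lambda_i}{\lambda_j},\qquad\lambda_i^2|\nabla_{z_i}\log q_{ij}|^2=1-4q_{ij}^2.
\end{equation}

\step{Case (a).} Let $Z_j:=(c_j\lambda_j,0)$, where
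$$
c_j:=\sum_{k=1}^n\min\big(\max(\lambda_k/\lambda_j,1),2\big).
$$
Then $c_j\lambda_j$ is a Lipschitz function of the scales. Consider a pair with $\lambda_i\leq\lambda_j$. If $\lambda_j\leq2\lambda_i$, then \eqref{eq:logq} gives $Z\log q_{ij}=c_i+c_j+o(1)$. If $\lambda_j>2\lambda_i$, then $c_i\geq c_j+1$, and \eqref{eq:logq} gives $Z\log q_{ij}\geq c_i-c_j-o(1)$. Thus $Z\cI\geq(D-o(1))\bq$, and we take $A=0$.

\step{Case (b).} For $i<n$ set
$$
\alpha_i:=\sum_{k>i}q_{ik}^D,\qquad\sigma_i:=\sum_{k>i}\iota_i\iota_kq_{ik}^D,\qquad c_i:=(n-i)\frac{\sigma_i}{\alpha_i}.
$$
Let $c_n:=0$ and $Z_i:=(c_i\lambda_i,0)$. Since $c_i$ depends only on the bubbles $k\geq i$, \eqref{eq:logq} gives $|c_i'|\lesssim|z'|/\lambda_i$, so the first two bounds in \eqref{eq:field} hold. If $i<j<k$, the triangle inequality yields
$$
\frac1{q_{jk}}\leq\frac{2\lambda_i}{\lambda_k}\frac1{q_{ij}}+\frac{2\lambda_i}{\lambda_j}\frac1{q_{ik}},
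$$
so $\min(q_{ij},q_{ik})=o(q_{jk})$. Hence all the terms of $\alpha_i$ except the largest one are $o(\bq)$, and $\sigma_i^2/\alpha_i\geq2|\sigma_i|-\alpha_i\geq\alpha_i-o(\bq)$. Since $|c_k|\leq n-i-1$ for $k>i$, we get from \eqref{eq:logq}
$$
Z\cI\geq D\sum_{i<n}\big(c_i\sigma_i-(n-i-1)\alpha_i\big)-o(\bq)\geq(D-o(1))\bq.
$$
Again we take $A=0$.

\step{Case (c).} We can assume that both signs occur. If $n=2$, then $\cI=-\bq$, and we take $Z=0$, $A=c=1$. If $n=3$, we can assume that $\iota_1=\iota_2=-\iota_3$. Let
$$
Z_1:=\lambda_1^2\nabla_{z_1}\log q_{12},\qquad Z_2:=\lambda_2^2\nabla_{z_2}\log q_{12},\qquad Z_3:=0.
$$
These functions are smooth and homogeneous of degree $1$ in $(\lambda_1,\lambda_2,y_1-y_2)\neq0$, hence Lipschitz. By \eqref{eq:logq}, $|Z_j|\leq\lambda_j$ and
$$
Z\cI\geq D\big(2q_{12}^D-q_{13}^D-q_{23}^D\big)-o(\bq)=\frac{3D}{2}\cI+\frac D2\bq-o(\bq).
$$
We take $A=3D/2$.
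\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $G(T):=\int_{t_0}^T\cN^2\ud t$, so that $G(T)=o(T)$. By \eqref{eq:mod},
\begin{equation}\label{eq:zG}
|z(T)|\lesssim1+\sqrt{TG(T)},
\end{equation}
so it suffices to prove that $G(T)\lesssim T^\gamma$.

\step{Step 1 -- Case (d).}
By \eqref{eq:energy} and \eqref{eq:modes}, we have $\cN^2\leq C\bq+C\ddt\sum_j\lambda_ja_jb_j$ for $t$ large. Since $\lambda_j=o(t)$, there is $\gamma\in(0,1)$ such that
$$
G(t)\leq Ct^\gamma+o(t)G'(t).
$$
Integrating over $[T,2T]$, we get $G(T)\leq CT^\gamma+\frac14G(2T)$ for $T$ large. We iterate this inequality and use $G(T)=o(T)$ to conclude that $G(T)\lesssim T^\gamma$.

\step{Step 2 -- Almost uniform motion.}
From now on we assume (a), (b) or (c). Let $\gamma\in(0,1)$ and suppose for contradiction that $G(T)/T^\gamma$ is unbounded. Let $T_m$ be a maximum point of $G(T)/(T^\gamma+T/m)$ on $[t_0,\infty)$. The maximum values tend to infinity, so $T_m\to\infty$. Put $v_m^2:=G(T_m)/T_m$. Then $v_m\to0$, $T_mv_m\to\infty$ and
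\begin{equation}\label{eq:peakG}
G(sT_m)\leq\max(s,s^\gamma)\,T_mv_m^2\qquad\text{for }s\geq t_0/T_m.
\end{equation}
From $u=U+g$ and $N-2>\frac52$ we obtain
$$
\int_{|x|\geq r}e(u)\ud x\lesssim\cN^2+(|z|/r)^{5/2}.
$$
Thus \eqref{eq:H} follows from \eqref{eq:zG} and \eqref{eq:peakG}. Let $\chi_m$, $\zeta$, $\ell$ and $\mu$ be as in Subsection~\ref{ssec:rescaled}. Along a further subsequence, $v_m^{-2}\cN(sT_m)^2\ud s$ converges to a measure $\wt\mu\geq\mu$ on $(0,\infty)$. By \eqref{eq:peakG},
\begin{equation}\label{eq:nonzero}
\wt\mu\big([\tfrac12,1]\big)\geq1-2^{-\gamma}>0.
\end{equation}
For $s\geq1$ we have $\ell(s)^2/s\leq\ell(s)\ell'(s)=\mu((0,s))\leq s$. By convexity, $\ell'(s)$ and $\ell(s)/s$ increase to the same limit $c_\infty\in[0,1]$. Therefore
\begin{equation}\label{eq:d}
\mu((0,S))=c_\infty^2S+o(S),\qquad d(S):=\mu((0,S))-\frac{\ell(S)^2}{S}=o(S)\qquad\text{as }S\to\infty.
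\end{equation}
We will show that for all $S\geq1$ and all non-negative $\theta\in C_c^\infty((0,1))$,
\begin{equation}\label{eq:key}
\int\theta(s/S)\ud\wt\mu(s)\leq C_\theta\sqrt{S\,d(S)},
\end{equation}
with $C_\theta$ independent of $S$.

Fix $S$ and $\theta$, and put $\xi:=\zeta(S)/S$, so that $|\xi|_*\leq1$. Let $J\subset(0,1)$ be a compact interval containing the support of $\theta$, and let $J_m:=ST_mJ$. Until the end of Step~4, $t\in J_m$, $m$ is large, and the constants do not depend on $S$ or $m$. Define
$$
\cN_m:=\cN+v_m,\qquad\cD_m:=\|\chi_mu_t-v_m\Phi\xi\|_{L^2}+\epsilon_m\cN_m.
$$
Each of the finitely many factors $o(1)$ met below tends to $0$ uniformly on $J_m$. We choose $\epsilon_m\to0$ larger than all of them and than $v_m^{1/10}$. The limit measure in \eqref{eq:defect} has mass exactly $d(S)$ on $(0,S)$. Also $\int_{J_m}\cN_m^2\leq4ST_mv_m^2$. By the Cauchy--Schwarz inequality,
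\begin{equation}\label{eq:ND}
\limsup_{m\to\infty}\frac1{T_mv_m^2}\int_{J_m}\cN_m\cD_m\ud t\leq2\sqrt{S\,d(S)}.
\end{equation}

Call a function $Y$ on $J_m$ \emph{negligible} if there is a Lipschitz function $B$ such that
$$
Y\leq B'+C\cN_m\cD_m,\qquad|B|\leq CST_m\,\cN_m\cD_m.
$$
Linear combinations of negligible functions with non-negative coefficients are negligible. If $Y$ is negligible, an integration by parts gives $\int\theta(t/(ST_m))Y\ud t\leq C_\theta\int_{J_m}\cN_m\cD_m\ud t$. In view of \eqref{eq:ND}, estimate \eqref{eq:key} will follow once we know that $\cN^2$ is negligible.

\step{Step 3 -- Coercivity.}
Since $\ell\leq S$ on $[0,S]$, we have $|z|\lesssim ST_mv_m$ on $J_m$. In particular, $\chi_m=1$ on $|x-y_j|\leq R_m\lambda_j$ for some $R_m\to\infty$. So, for every $\Psi\in L^2$,
\begin{equation}\label{eq:proj}
\la\Psi_{\uln{z_j}},u_t\ra=v_m\sum_a\xi_{j,a}\la\Psi,\Phi_{j,a}\ra+O(\cD_m).
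\end{equation}
By \eqref{eq:mod} we obtain $|z'-v_m\xi|\lesssim\cD_m$. As $g_t=u_t-\Phi z'$, this gives
\begin{equation}\label{eq:gt}
\|\chi_mg_t\|_{L^2}\lesssim\cD_m.
\end{equation}

By \eqref{eq:modes} and the bound $|\lambda_ja_jb_j|\lesssim ST_mv_m\cN^2$, each $a_j^2$ is negligible.

Next, let $B:=-\la u_t,\chi_m^2g\ra$. Hardy's inequality gives $|B|\lesssim v_m^{1/10}T_m\cN^2$ and $\int|\nabla\chi_m|^2g^2=o(\cN^2)$. We have $\partial_t^2u=\Delta g+f(U+g)-f(U)+\cR$, and $f(U+g)-f(U)-f'(U)g$ is $o(\cN)$ in $L^{(p+1)/p}$. Using \eqref{eq:R} and \eqref{eq:gt}, we find
$$
\int|\nabla(\chi_mg)|^2-f'(U)(\chi_mg)^2\ud x=B'+O(\cN_m\cD_m).
$$
The function $\chi_mg$ satisfies \eqref{eq:orth}, and $\lambda_j^{-1}\la\cY_{\uln{z_j}},\chi_mg\ra=a_j+o(\cN)$. By Lemma~\ref{lem:coer}, $\|\chi_mg\|_{\dot H^1}^2$ is negligible. Since
$$
\int W_j^{p-1}g^2\lesssim\|\chi_mg\|_{\dot H^1}^2+o(\cN^2),
$$
the integrals $\int W_j^{p-1}g^2$ are negligible as well.

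\step{Step 4 -- The forces.}
Define $\pi_j\in\bR^{N+1}$ by
$$
\pi_{j,a}:=\la(\Phi_{j,a})_{\uln{z_j}},u_t\ra-v_m\sum_b\xi_{j,b}\la\Phi_{j,a},\Phi_{j,b}\ra.
$$
By \eqref{eq:proj}, $|\pi_j|\lesssim\cD_m$. Write $\partial_a$ for $\partial/\partial z_{j,a}$. Since $(\Phi_{j,a})_{\uln{z_j}}=\iota_j\partial_aW_j$, we have
\begin{equation}\label{eq:dpi}
\lambda_j\pi_{j,a}'=\la\partial_t^2u,(\Phi_{j,a})_{z_j}\ra+\iota_j\sum_bz_{j,b}'\la\lambda_j\partial_a\partial_bW_j,u_t\ra.
\end{equation}
The matrix $\la\partial_aW_j,\partial_cW_j\ra$ does not depend on $z_j$. Hence $\la\partial_a\partial_bW_j,\partial_cW_j\ra$ is antisymmetric in $(a,c)$. It is also symmetric in $(a,b)$, so it vanishes. In other words, $\lambda_j\partial_a\partial_bW_j=\Psi_{\uln{z_j}}$ for a fixed $\Psi\in L^2$ orthogonal to all the $\Phi_{j,c}$. By \eqref{eq:proj}, the last term of \eqref{eq:dpi} is $O(\cN_m\cD_m)$.

For the first term we use \eqref{eq:force} with $\Psi=\Phi_{j,a}$. The part linear in $g$ vanishes, and the sum over $i$ equals $\sum_{i\neq j}\iota_i\iota_j\lambda_j\partial_a\omega_{ij}$. By Lemma~\ref{lem:inter},
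$$
\lambda_j\pi_j'=\kappa\lambda_j\nabla_{z_j}\cI+O\Big(\int W_j^{p-1}g^2+\cN_m\cD_m\Big).
$$
Let $Z_j$ be given by Lemma~\ref{lem:field} and put $B:=\sum_jZ_j\cdot\pi_j$. Then $|B|\lesssim ST_mv_m\cD_m$ and
$$
\kappa Z\cI\leq B'+C\sum_j\int W_j^{p-1}g^2+C\cN_m\cD_m.
$$
By Step~3, $Z\cI$ is negligible. By \eqref{eq:field} and \eqref{eq:energy},
$$
c\,\bq\leq Z\cI-A\cI\leq Z\cI+C\sum_ja_j^2+o(\bq),
$$
so $\bq$ is negligible. The first estimate in \eqref{eq:energy} now shows that $\cN^2$ is negligible, and \eqref{eq:key} is proved.

\step{Step 5 -- The contradiction.}
Take $\theta=1$ on $[\frac13,\frac23]$. From $\mu\leq\wt\mu$, \eqref{eq:d} and \eqref{eq:key} we get $\frac13c_\infty^2S\leq o(S)$ as $S\to\infty$, so $c_\infty=0$. Then $\ell\equiv0$, and $d\equiv0$ by \eqref{eq:mu}. Applying \eqref{eq:key} again, with $S=2$ and $\theta=1$ on $[\frac14,\frac12]$, we obtain $\wt\mu([\frac12,1])=0$. This contradicts \eqref{eq:nonzero}.
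\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
Theorem~\ref{thm:rate}, applied to $u(t)$ and to $u(-t)$, gives \eqref{eq:growth} at each infinite end. The conclusion follows from Theorem~\ref{thm:general}.
\end{proof}

\appendix
\section{Elementary lemmas}

We write $\nabla X(\nabla u,\nabla u):=\sum_{i,k}\partial_{x_i}X^k\,\partial_{x_i}u\,\partial_{x_k}u$.

\begin{lemma}\label{lem:identities}
Let $u$ be a solution of \eqref{eq:nlw}. Let $X(t,x)\in\bR^N$ and $\phi(t,x)\in\bR$ be locally Lipschitz. Suppose that $|X|+|\nabla_{t,x}X|$ and $(1+|x|)(|\phi|+|\nabla_{t,x}\phi|)$ are bounded on compact time intervals. Then
\begin{align*}
\ddt\int u_t\,X\cdot\nabla u&=\int u_t\,X_t\cdot\nabla u-\nabla X(\nabla u,\nabla u)+\dv X\Big(\frac12|\nabla u|^2-\frac12u_t^2-F(u)\Big),\\
\ddt\int\phi uu_t&=\int\phi_tuu_t+\phi\big(u_t^2-|\nabla u|^2+|u|^{p+1}\big)-u\nabla\phi\cdot\nabla u.
\end{align*}
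\end{lemma}
\begin{proof}
The second identity is obtained by pairing the equation, which holds in $\dot H^{-1}$, with $\phi u\in H^1$. For the first one, let $u^\epsilon$ be a mollification of $u$ in $x$. Integrating by parts, we see that $u^\epsilon$ satisfies the identity with the additional term $\la f(u)^\epsilon-f(u^\epsilon),X\cdot\nabla u^\epsilon\ra$.

Put $k:=\frac{2(N+1)}{N-1}$. On a compact time interval the Strichartz norms of $u$ in $L^k_t\dot B^{1/2}_{k,2}$ and $L_{t,x}^{2(N+1)/(N-2)}$ are finite. Hence $\|u(\cdot+y)-u\|_{L^k_{t,x}}=o(|y|^{1/2})$ as $y\to0$ in $\bR^N$, and $|u|^{p-1}\in L_{t,x}^{(N+1)/2}$. It follows that $\|\nabla u^\epsilon\|_{L^k_{t,x}}=o(\epsilon^{-1/2})$ and, by H\"older's inequality, that $\|f(u)^\epsilon-f(u^\epsilon)\|_{L^{k'}_{t,x}}=o(\epsilon^{1/2})$. The additional term thus tends to $0$ in $L^1_t$.
\end{proof}

\begin{lemma}\label{lem:sphere}
For $u\in\dot H^1(\bR^N)$ and almost all $r>0$,
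$$
\int_{|x|=r}|u|^{p+1}\lesssim\Big(\int_{|x|\geq r}e(u)\ud x\Big)^{\frac{p-1}{2}}\int_{|x|=r}\Big(|\nabla_{\!\top}u|^2+\frac{u^2}{r^2}\Big),
$$
with a constant depending only on $N$.
\end{lemma}
\begin{proof}
By scaling we can take $r=1$. By H\"older's inequality on the unit sphere, the left hand side is at most $\|u\|_{L^{2(N-1)/(N-2)}}^{p-1}\|u\|_{L^{2(N-1)/(N-3)}}^2$. We bound the first factor by the trace inequality for $H^1(1<|x|<2)$, and the second one by the Sobolev inequality on the sphere.
\end{proof}

The last lemma collects classical interaction estimates, see \cite{Bahri}.

\begin{lemma}\label{lem:inter}
Let $\kappa:=W(0)\int W^p$ and $\omega_{ij}=\int W_i^pW_j$. As $\bq\to0$,
$$
\omega_{ij}=\kappa q_{ij}^D+o(\bq),\qquad\lambda_j\nabla_{z_j}\omega_{ij}=\kappa\lambda_j\nabla_{z_j}q_{ij}^D+o(\bq),
$$
and $\int M_1^{p+1-a}M_2^a=o(\bq)$ for every $a\in(1,p+1]$.
\end{lemma}
\begin{proof}
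It suffices to consider two bubbles. The integrals are invariant under conformal maps of $\bR^N$, which act on the parameters $z$ by the isometries of the hyperbolic half-space. Moreover, $1/(2q_{ij})$ is the hyperbolic cosine of the distance between $z_i$ and $z_j$. Hence the integrals are functions of $q_{ij}$ alone. We compute them for $z_i=(\epsilon,0)$ and $z_j=(1,0)$, so that $q_{ij}=\epsilon/(1+\epsilon^2)$. By dominated convergence, as $\epsilon\to0$,
$$
\omega_{ij}=\epsilon^D\int W(x)^pW(\epsilon x)\ud x=(\kappa+o(1))\epsilon^D,\qquad
\epsilon\partial_\epsilon\omega_{ij}=\epsilon^D\int W(x)^p\Lambda W(\epsilon x)\ud x=(D\kappa+o(1))\epsilon^D.
$$
Together with \eqref{eq:logq}, this gives the first two estimates.

The regions $|x|\leq\sqrt\epsilon$ and $|x|\geq\sqrt\epsilon$ are exchanged by an inversion which also exchanges the bubbles. In the second region $M_1=W$ and $M_2\lesssim\epsilon^D|x|^{-2D}$. Therefore
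$$
\int M_1^{p+1-a}M_2^a\lesssim\epsilon^{aD}\int_{|x|\geq\sqrt\epsilon}W^{p+1-a}|x|^{-2aD}\ud x\lesssim\big(\epsilon^{aD}+\epsilon^{N/2}\big)|\log\epsilon|,
$$
which is $o(\epsilon^D)$.
\end{proof}

\end{document}
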